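\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Wave patterns under large perturbations]{Asymptotics toward contact and rarefaction waves for large solutions of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation in one space dimension, with data joining two Maxwellians whose Riemann solution consists of a contact discontinuity and two rarefaction waves. We prove that the associated wave pattern is asymptotically stable under perturbations of arbitrary size. The waves may have any strength, provided that the pattern is initially wide enough in terms of the size of the perturbation. For waves that are weak in terms of that size, no condition on the width is needed. The data are only assumed to be bounded with all polynomial velocity weights and to have finite relative entropy, so they may be discontinuous and may contain vacuum. The main point is a pointwise bound, uniform in time, which tolerates the infinite total entropy production of the pattern. It implies that the solution spends only a bounded amount of time away from the pattern.
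\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem}
A gas of hard spheres with slab symmetry is described by a density $F(t,x,\xi)\geq0$, $x\in\R$, $\xi\in\R^3$, which solves
\begin{equation}\label{B}
\T F:=\partial_tF+\xi_1\partial_xF=Q(F,F),\qquad F(t_0)=F_0 .
\end{equation}
Here $Q(F,G)=Q^+(F,G)-\nu_GF$, with
\[
Q^+(F,G)=\iint|\xi-\xi_*|F'G'_*\,d\sigma d\xi_*,\qquad \nu_G=\int|\xi-\xi_*|G_*\,d\xi_* .
\]
The measure $d\sigma$ is the uniform probability on $\mathbb S^2$, primes and stars denote evaluation at $\xi',\xi_*,\xi'_*$, and $\xi',\xi'_*=\frac12(\xi+\xi_*)\pm\frac12|\xi-\xi_*|\sigma$. A state $U=(v,u,\theta)$, with specific volume $v>0$, velocity $u\in\R^3$ and temperature $\theta>0$, has pressure $p=\theta/v$ and Maxwellian
\[
M_U=v^{-1}(2\pi\theta)^{-3/2}e^{-|\xi-u|^2/(2\theta)} .
\]

Suppose that $F_0$ approaches $M_{U_\pm}$ as $x\to\pm\infty$. One expects $F$ to exist for all time and to approach the wave pattern selected by the Riemann problem with data $U_\pm$. Duan, Yang and Yu \cite{DYY} single out this question for the Boltzmann and Landau equations, and answer it for small perturbations of a weak contact wave in the Landau case. To our knowledge, all stability theorems in the literature for wave patterns of these two equations concern small perturbations. Our aim is to allow perturbations of any size, for hard spheres and for the patterns without shocks.

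As in \cite{DYY,HXY}, we compare the solution with the pattern in the mass coordinate $y=Y(t,x)$, defined by
\[
\partial_xY=\rho:=\int F\,d\xi,\qquad \partial_tY=-\int\xi_1F\,d\xi,\qquad Y(t_0,0)=0 .
\]
In this coordinate the Euler equations read
\begin{equation}\label{Euler}
v_t=u_{1y},\qquad u_{1t}+p_y=0,\qquad \tfrac32\theta_t+pu_{1y}=0 .
\end{equation}

\begin{definition}\label{pattern}
Let $u_\pm=(u_{1\pm},0,0)$. Assume that the Riemann problem for \eqref{Euler} is solved by a $1$-rarefaction from $U_-$ to a state $U_-^*$, a contact discontinuity from $U^*_-$ to a state $U_+^*$, and a $3$-rarefaction from $U^*_+$ to $U_+$. Any of these waves may be absent. The states $U^*_\pm$ have a common pressure $p_*$ and a common velocity, which we take to be zero by a Galilean transformation. The wave pattern is
\[
\bar U(t,y)=U^r_-+U^c+U^r_+-U^*_--U^*_+,\qquad \bar M(t,x,\xi)=M_{\bar U(t,Y(t,x))}(\xi).
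\]
Here $U^c$ is the viscous contact wave \eqref{contact}. The waves $U^r_\pm$ are the rarefactions centered at $(0,0)$, with their corners rounded as in Subsection \ref{sec.pattern}. The rounding changes them by $O(t^{-1/2})$ uniformly in $y$.
\end{definition}

At time $t$ the contact wave has width $\sqrt t$ and the fans have width proportional to $t$. Thus $t_0$ measures the initial width of the pattern.

\subsection{Norms and main result}
We set
\[
\|F\|_{\infty,k}=\sup_{x,\xi}\jx^k|F|,\qquad \jx=\sqrt{1+|\xi|^2},\qquad \eta(a|b)=a\log\frac ab-a+b .
\]
Data are everywhere defined Borel functions. A \emph{solution} is a nonnegative Borel function which is absolutely continuous and satisfies \eqref{B} along every characteristic, and whose norms $\|F(t)\|_{\infty,k}$ are all locally bounded in $t$.

\begin{theorem}\label{main}
Let $\mathcal K$ be a compact set of states, and let $E_0$ and $B_0,B_1,\dots$ be arbitrary positive numbers. There is $t_*$, depending only on these, with the following property. Let $\bar U$ be a wave pattern with $U_\pm,U_\pm^*\in\mathcal K$, let $t_0\geq t_*$, and let $F_0\geq0$ satisfy
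\begin{equation}\label{data}
\|F_0\|_{\infty,k}\leq B_k\quad(k=0,1,\dots),\qquad \iint\eta(F_0|\bar M(t_0))\,d\xi dx\leq E_0 .
\end{equation}
Then \eqref{B} has a unique global solution. For every $k$ it satisfies
\begin{equation}\label{bounds}
\sup_{t\geq t_0}\|F(t)\|_{\infty,k}<\infty,\qquad \sup_{t\geq t_0}\iint\eta(F|\bar M)\,d\xi dx\leq C(\mathcal K)(1+E_0),
\end{equation}
and
\begin{equation}\label{conv}
\lim_{t\to+\infty}\|F(t)-\bar M(t)\|_{\infty,k}=0 .
\end{equation}
\end{theorem}

For weak waves, the hypothesis does not need to refer to the pattern.

\begin{corollary}\label{cor}
Given $U_-$, $E_0$ and $(B_k)$, there is $\delta_0>0$ with the following property. Let $U_\pm$ be as in Definition \ref{pattern} with $|U_+-U_-|\leq\delta_0$. Let $F_0\geq0$ satisfy $\|F_0\|_{\infty,k}\leq B_k$ for all $k$ and
\[
\int_{x<0}\int\eta(F_0|M_{U_-})\,d\xi dx+\int_{x>0}\int\eta(F_0|M_{U_+})\,d\xi dx\leq E_0 .
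\]
Then \eqref{B} with $t_0=0$ has a unique global solution. It is bounded uniformly in time in each norm $\|\cdot\|_{\infty,k}$, and \eqref{conv} holds.
\end{corollary}

\begin{remark}
On an interval of any prescribed length, the data may be any nonnegative function obeying the bounds $B_k$, for instance vacuum or two colliding beams. In Theorem \ref{main} the ratio $\theta_+/\theta_-$ is unrestricted. On the other hand, $t_*$ and $\delta_0$ depend on the size of the data. We do not prove convergence for a strong wave issued from a sharp jump, and we do not treat shocks or the Landau operator.
\end{remark}

\subsection{Relevant literature}
For the cutoff Boltzmann equation, stability under small perturbations was proved for shock profiles by Liu and Yu \cite{LY}, for rarefaction waves by Liu, Yang, Yu and Zhao \cite{LYYZ}, and for contact waves by Huang and Yang \cite{HY} and Huang, Xin and Yang \cite{HXY}. Wang and Yu \cite{WY} treated the superposition of three weak waves. Weak contact waves of the Landau equation are studied in \cite{DYY} and, with optimal rates, in \cite{DHLX}. These works assume smallness in Sobolev norms with a Gaussian weight. Near a constant Maxwellian, Duan, Huang, Wang and Yang \cite{DHWY} allow large amplitudes, but they require small relative entropy.

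Large perturbations of contact waves have been treated for the Navier--Stokes equations, by Huang and Wang \cite{HW} and recently by Li and Liu \cite{LL}. There the wave strength is small in terms of the data. Corollary \ref{cor} is a kinetic counterpart of their stability statements.

The large data theory of \eqref{B} grew out of the work of Tartar \cite{Ta} and Bony \cite{Bo} on discrete velocity models. Truncated collision kernels were treated in \cite{Ar,Ce,BCP,Wy}. For hard spheres, Zhu \cite{Zhu} has recently shown that pointwise bounds propagate on every finite time interval, which gives global well-posedness. We need bounds that are uniform in time in the presence of a wave pattern, and we prove them directly. We claim no priority for bounds on finite time intervals.

\subsection{Key points of the proof}
The first point is Proposition \ref{uniform}. The integral of $Q^+(F,F)$ over a plane $\xi_1=a$ is at most $\rho^2$. In turn, $\rho^2$ is controlled by the supremum of the $\xi_1$-marginal of $F$ times the rate at which particles cross a line of slope $a$. This permits Tartar's method of integration along lines \cite{Ta}. Collisions are counted with an interaction potential of the type of \cite{Gl,Bo}, combined with the entropy production as in \cite{Ce}. The resulting bound is uniform in time even if entropy is produced forever at a small rate, as happens for a wave pattern.

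The second point is a relative entropy identity with respect to a Chapman--Enskog approximation $\bar F$ of the pattern, in the spirit of the method used for hydrodynamic limits \cite{SR}. Its dissipation vanishes at $F=\bar F$ and can be integrable in time. While it stays integrable, compactness shows that $F$ is uniformly close to the pattern outside a set of times of bounded measure. The pattern varies slowly, so these times cost little. At the other times we work with $\sqrt F$, which avoids derivatives and Gaussian weights.

The third point concerns the term $\iint\omega^2|U-\bar U|^2$, where $\omega$ is a heat kernel. In \cite{HLM,DYY} it is absorbed because the wave is weak. Here we bound it by the initial entropy. Sound waves leave the contact layer, as in \cite{HLM}. The entropy and shear modes are handled through antiderivatives, a device used in \cite{HXY}, with a weight that is a supersolution of the adjoint diffusion equation for every wave strength.

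\subsection{Organization of the paper}
Section \ref{sec.pre} contains preliminaries and the construction of $\bar F$. The three points above occupy Sections \ref{sec.point}, \ref{sec.ent} and \ref{sec.macro}. The main results are proved in Section \ref{sec.end}. Estimates on $Q$ and local existence are deferred to the appendix.

\medskip
\noindent{\it Notations.} The letter $\chi$ stands for any of the collision invariants $1,\xi_i,|\xi|^2/2$. We write $d\Omega=|\xi-\xi_*|\,d\sigma d\xi_*d\xi$, $\Delta g=g'+g'_*-g-g_*$, and
\[
D(F)=\int\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2d\Omega,\qquad \rho_k=\int\jx^kF\,d\xi,\qquad \N_k=\int\jx^k\nu_FF\,d\xi .
\]
The norm and inner product of $L^2(\R_y)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. The exponent $N$ is an absolute constant, which is increased finitely many times.

\section{Preliminaries}\label{sec.pre}

\subsection{The collision operator}
The next two lemmas are proved in the appendix. Let $k_0=300$ and
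\[
\varpi_k=\min(\jx,\langle\xi_*\rangle)^{k+1},\qquad b_k=\iint\varpi_kFF_*\,d\xi d\xi_* .
\]

\begin{lemma}\label{lemQ}
Let $F\geq0$ and $G$ be functions of $\xi$, bounded with all polynomial weights. Then
\begin{gather}
\jx^k|Q^+(F,G)|\leq C\|\jx^{k+1}F\|_{L^2}\|\jx^{k+1}G\|_{L^2},\label{Q2}\\
\int_{\xi_1=a}\jx^kQ^+(F,F)\,d\xi_2d\xi_3\leq C_k\rho\rho_k\quad\text{for every }a\in\R,\label{Qplane}\\
\int\jx^kQ^+(F,F)\,d\xi\leq\tfrac18\N_k+C_kb_k\quad\text{for }k\geq k_0,\label{Povzner}\\
\N_0\leq4\iint|\xi_1-\xi_{*1}|FF_*+4D(F),\qquad \int|Q(F,F)|\,d\xi\leq2\sqrt{\N_0D(F)}.\label{QD}
\end{gather}
If $F_j\rightharpoonup F$ weakly-$*$ with uniform bounds in all these norms, then $Q^+(F_j,F_j)\to Q^+(F,F)$ pointwise.
\end{lemma}

\begin{lemma}\label{local}
Let $F_0\geq0$ have all norms $\|F_0\|_{\infty,k}$ finite. Then \eqref{B} has a unique solution on an interval whose length depends only on a bound for $\|F_0\|_{\infty,k_0}$. On this interval, for $k\geq k_0$,
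\[
\|F(t)\|_{\infty,k}\leq\|F_0\|_{\infty,k}\exp\big(C_k\|F_0\|_{\infty,k_0}(t-t_0)\big).
\]
\end{lemma}

Let $M=M_U$ and $L_MG=Q(M,G)+Q(G,M)$. We use the following known facts, whose constants are locally uniform in $U$ by translation and scaling.
\begin{itemize}
\item[(F1)] If $D(F)=0$, then $F$ is a Maxwellian or zero. If $\int g\chi M\,d\xi=0$ for all $\chi$, then $\int(\Delta g)^2MM_*\,d\Omega\geq c\int\jx g^2M\,d\xi$. See \cite{CIP}.
\item[(F2)] For $k>2$, the operator $L_M$ has a bounded inverse on the space of $G\in L^1(\jx^kd\xi)$ with $\int\chi G\,d\xi=0$ for all $\chi$. This is the spatially homogeneous case of the spectral gap theorem in \cite[Section 4]{GMM}.
\end{itemize}

\subsection{Burnett functions}
With $\mathsf c=\xi-u$, put
\[
A_0(U)=\tfrac12\mathsf c_1(|\mathsf c|^2-5\theta),\qquad A_i(U)=\mathsf c_1\mathsf c_i-\tfrac13\delta_{1i}|\mathsf c|^2\quad(i=1,2,3).
\]
The adjoint of $L_M$ is $L_M^*\alpha=\iint|\xi-\xi_*|M_*\Delta\alpha\,d\sigma d\xi_*$. By (F2) and duality there are unique functions $\alpha_i(U)$ of polynomial growth with
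\begin{equation}\label{Burnett}
L_M^*\alpha_i=v^{-1}A_i,\qquad \int\alpha_i\chi M\,d\xi=0\qquad(i=0,\dots,3).
\end{equation}
Take finite differences in $U$ in \eqref{Burnett} and use (F2) again. This shows that $\alpha_i$ is smooth in $U$ and that each of its derivatives has polynomial growth in $\xi$. Reflections of the components of $\mathsf c$ show that $\int\alpha_iA_jM\,d\xi=0$ for $i\neq j$. For $i=j$ this integral is negative by (F1). The heat conductivity is $\kappa(\theta)=-v\theta^{-2}\int\alpha_0A_0M\,d\xi$.

\subsection{The wave pattern}\label{sec.pattern}
The viscous contact wave is
\begin{equation}\label{contact}
U^c=\Big(\frac\Theta{p_*},\ \frac{2\kappa(\Theta)\Theta_y}{5\Theta}(1,0,0),\ \Theta\Big),\qquad \frac52\Theta_t=\Big(\frac{p_*\kappa(\Theta)}{\Theta}\Theta_y\Big)_y .
\end{equation}
Here $\Theta=\Theta(z)$, $z=y/\sqrt t$, is the monotone self-similar solution with limits $\theta^*_\pm$. It exists for all positive $\theta^*_\pm$, see \cite{DP}. Its equation has the form $(a(\Theta)\Theta')'=-z\Theta'/2$ with $a>0$. Integrating it for $a(\Theta)\Theta'$ shows that $\Theta-\theta^*_\pm$ and its derivatives are $O(|\theta^*_+-\theta^*_-|e^{-4c_1z^2})$ for $\pm z\geq0$, with $c_1=c_1(\mathcal K)>0$.

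A centered rarefaction has the form $\mathcal U(\lambda^0)$. Here $\mathcal U$ is the rarefaction curve, parametrized by the characteristic speed, and $\lambda^0$ is the projection of $y/t$ onto an interval $[\lambda_1,\lambda_2]$ not containing $0$. We define $U^r_\pm=\mathcal U(\lambda)$, where $\lambda$ is the convolution in $y$ of $\lambda^0$ with a fixed even nonnegative mollifier, rescaled to have support $[-\sqrt t,\sqrt t]$. Then $0\leq\lambda_y\leq1/t$, and $\lambda=\lambda^0$ outside the layers $|y-\lambda_jt|\leq\sqrt t$. In these layers $\lambda_t+\lambda\lambda_y$, $\lambda_{yy}$ and $\lambda_{ty}$ are $O(t^{-3/2})$.

From now on $t$ is large in terms of $\mathcal K$, so that the fans and layers lie in a region $c_2t\leq|y|\leq C_2t$. Put
\begin{gather*}
\omega=t^{-1/2}e^{-c_1y^2/t},\qquad r_1=\omega+t^{-1}\mathbf 1_{|y|\leq C_2t},\\
r=\omega^3+\omega\mathbf 1_{|y|\geq c_2t}+t^{-3/2}\mathbf 1_{\rm layers}+t^{-2}\mathbf 1_{|y|\leq C_2t},\qquad r_2=\omega^2+r .
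\end{gather*}
Then $r_1^2\leq Cr_2$, $r_1r_2\leq Cr$, $\|r\|_{L^1}\leq Ct^{-1}$ and $\|r\|\leq Ct^{-5/4}$. For $|y|\leq c_2t$ we have $\bar U=U^c$, while for $\pm y\geq c_2t$ the difference $U^c-U^*_\pm$ and its derivatives are $O(r)$. Hence
\begin{equation}\label{Ubar}
\begin{gathered}
|\bar U_y|\leq Cr_1,\qquad |\bar U_t|+|\bar u_y|\leq C(\omega^2+t^{-1}\mathbf 1_{|y|\leq C_2t}),\\
|\bar U_{yy}|\leq Cr_2,\qquad|\bar U_{ty}|+|\bar u_{yy}|\leq Cr,\qquad \bar u_{1y}\geq-C\omega^2,
\end{gathered}
\end{equation}
and
\begin{equation}\label{NS}
|\bar v_t-\bar u_{1y}|+|\bar u_{1t}+\bar p_y|+\Big|\frac32\bar\theta_t+\bar p\bar u_{1y}-\Big(\frac{\kappa(\bar\theta)}{\bar v}\bar\theta_y\Big)_y\Big|\leq Cr .
\end{equation}

We define the approximate solution by
\[
\bar F=\bar Me^{\hat\psi},\qquad \hat\psi=\tanh\psi,\qquad \psi=\bar\theta^{-2}\bar\theta_y\,\alpha_0(\bar U)+\bar\theta^{-1}\bar u_{1y}\,\alpha_1(\bar U).
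\]
Let $\ell[G](\xi)=\int(\xi_1-\xi_{*1})G_*\,d\xi_*$ and $\bar\T=\partial_t+\ell[\bar M]\partial_y$. On functions of $(t,Y(t,x),\xi)$ one has $\T=\partial_t+\ell[F]\partial_y$.

\begin{lemma}\label{residual}
One has $\bar\T\bar F-Q(\bar F,\bar F)=\bar F\mathcal R$, where $|\mathcal R|\leq Cr_2\jx^N$ and $\int\chi\bar F\mathcal R\,d\xi=O(r)$.
\end{lemma}

\begin{proof}
With $\bar{\mathsf c}=\xi-\bar u$, differentiation and \eqref{Burnett} give
\begin{equation}\label{CE}
\bar\T\log\bar M=L^*_{\bar M}\psi-\frac{\bar v_t-\bar u_{1y}}{\bar v}+\frac{\bar{\mathsf c}_1}{\bar\theta}(\bar u_{1t}+\bar p_y)+\frac{|\bar{\mathsf c}|^2-3\bar\theta}{2\bar\theta^2}\Big(\bar\theta_t+\frac23\bar p\bar u_{1y}\Big).
\end{equation}
The last three terms, as well as $\bar\T\hat\psi$, are $O(r_2\jx^N)$. Moreover
\[
Q(\bar F,\bar F)/\bar F=\iint|\xi-\xi_*|\bar F_*(e^{\Delta\hat\psi}-1)\,d\sigma d\xi_*=L^*_{\bar M}\psi+O(r_1^2\jx^N).
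\]
This proves the first bound. For the second, $\int\chi\bar F\mathcal R=\int\chi\bar\T(\bar M+\bar M\psi)+O(r_1r_2)$. The last integral is a combination of the residuals of $\bar U$ in the Navier--Stokes equations. These are $O(r)$ by \eqref{NS}, because the viscous terms are $O(r)$ by \eqref{Ubar}.
\end{proof}

\section{Uniform pointwise estimates}\label{sec.point}

This section does not involve the wave pattern.

\begin{proposition}\label{uniform}
Let $F$ be a solution on $[t_0,T]$ with $\|F_0\|_{\infty,k}\leq B_k$ for all $k$. Assume that, for some $R\geq1$ and all $t\in[t_0,T]$, $x\in\R$,
\begin{gather}
\int_x^{x+1}\!\!\int F(\jx^2+\log^+F)\leq R,\qquad \int_x^{x+R}\rho\geq1,\label{H1}\\
\int_x^{x+1}D(F)\leq\varepsilon_0+\mathcal D(t),\qquad \mathcal D\geq0,\qquad\int_{t_0}^T\mathcal D\,dt\leq R.\label{H2}
\end{gather}
If $\varepsilon_0$ is small in terms of $R$ and $(B_k)$, then $\|F(t)\|_{\infty,k}\leq C_k$ on $[t_0,T]$ for every $k$. Moreover, there is $T_0$ such that $\int\nu_F\,dt\geq1$ along every characteristic segment of duration $T_0$. The constants $C_k$ and $T_0$ depend only on $R$ and $(B_k)$, and not on $T$.
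\end{proposition}

All constants in this section have this dependence. We write $Q=Q(F,F)$ and $Q^+=Q^+(F,F)$. For a function $g(t,x)\geq0$, let $[g]$ be the supremum of its integrals over unit squares intersected with $[t_0,T]\times\R$.

\subsection{Transport estimates}
Let $F_\Lambda=(F-\Lambda M_{(1,0,1)})_+$ for $\Lambda\geq1$, and put
\[
n(t,x,a)=\int|\xi_1-a|F\,d\xi,\qquad n_\Lambda(t,x,a)=\int|\xi_1-a|F_\Lambda\,d\xi .
\]
Then $\nu_F(\xi)\geq n(\xi_1)$. Splitting at $|\xi|^2=\log\Lambda$ in \eqref{H1} gives
\begin{equation}\label{equi}
\int_x^{x+1}\!\!\int\jx F_\Lambda\leq\epsilon(\Lambda),\qquad \epsilon(\Lambda)\to0\ \text{ as }\Lambda\to\infty .
\end{equation}
For a bounded function $h\geq0$ on $\R$, comparison with a multiple of the indicator of an interval centered at $a$ gives
\begin{equation}\label{bath}
\Big(\int h\Big)^2\leq4\sup h\int|z-a|h(z)\,dz .
\end{equation}

\begin{lemma}\label{trace}
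Let $G,S\geq0$ and $\T G\leq S$. Then, for all $x_1$ and $a$,
\[
\int_s^t\!\!\int|\xi_1-a|\,G(\tau,x_1+a\tau,\xi)\,d\xi d\tau\leq\iint G(s)\,d\xi dx+\int_s^t\!\!\iint S\,d\xi dxd\tau .
\]
\end{lemma}

\begin{proof}
Bound $G$ by integrating along its characteristic. For fixed $\xi$, the position of this characteristic at any given time is an affine function of $\tau$ with slope $a-\xi_1$. Use this position as the variable of integration.
\end{proof}

\begin{lemma}\label{inter}
Let $G\geq0$ and $S=\T G$ decay exponentially in $x$ and rapidly in $\xi$. Let $\varpi(\xi,\xi_*)\geq0$ be symmetric and of polynomial growth, and let $0<\delta\leq\infty$. Write $\{\varpi;G,H\}$ for the integral of $\varpi G(x,\xi)H(x',\xi_*)$ over $|x-x'|<\delta$. Then
\[
\int_s^t\!\!\iiint|\xi_1-\xi_{*1}|\varpi GG_*\leq\sup_{[s,t]}\{\varpi;G,G\}+\int_s^t\Big(\{\varpi;|S|,G\}+\frac{\{|\xi_1-\xi_{*1}|\varpi;G,G\}}{2\delta}\Big)d\tau .
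\]
\end{lemma}

\begin{proof}
Let $j(z)=\operatorname{sgn}(z)(1-|z|/\delta)_+$, so that $j'=2\delta_0-\delta^{-1}\mathbf 1_{|z|<\delta}$. Differentiate
\[
\int j(x-x')\operatorname{sgn}(\xi_1-\xi_{*1})\,\varpi\, G(x,\xi)G(x',\xi_*)
\]
in time. The computation is justified by mollifying $j$, since translations are continuous in $L^2_x$.
\end{proof}

Integration along characteristics over a parallelogram gives, for every $\xi$, $a$ and $x_1<x_2$,
\begin{equation}\label{para}
(\xi_1-a)\Big[\int_s^tF(\tau,x+a\tau)\,d\tau\Big]_{x=x_1}^{x_2}=\int_{x_1}^{x_2}\Big(\int_s^tQ(\tau,x+a\tau)\,d\tau-\big[F(\tau,x+a\tau)\big]_{\tau=s}^t\Big)dx .
\end{equation}
The Lipschitz function $Y$ satisfies $\frac d{d\tau}Y(\tau,x+a\tau)=\int(a-\xi_1)F\,d\xi$ for almost every $x$. By \eqref{para}, the integrated form of this identity is continuous in $x$, so it holds on every line. Thus
\begin{equation}\label{Yline}
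\Big|\frac d{d\tau}Y(\tau,x+a\tau)\Big|\leq n(\tau,x+a\tau,a).
\end{equation}
From \eqref{H1}, averaging over a unit interval for the second bound, we also obtain
\begin{equation}\label{Ybound}
\begin{gathered}
R^{-1}|x-x'|-1\leq|Y(t,x)-Y(t,x')|\leq R(|x-x'|+1),\\
|Y(t,x)-Y(s,x)|\leq R(2+|t-s|).
\end{gathered}
\end{equation}
To a point $(t_1,x_1)$ we attach the weights
\[
\phi=e^{-|Y-Y(t_1,x_1)|/4},\qquad \zeta=e^{-|x-x_1|/(4R)} .
\]
By \eqref{Yline}, $|\T\phi|\leq\frac14\nu_F\phi$. For bounded $|t-t_1|$, \eqref{Ybound} gives $\phi\leq C\zeta$ everywhere and $\phi\geq c$ on $|x-x_1|\leq1$.

\subsection{Number of collisions and damping}
We first show that
\begin{equation}\label{count}
[\N_0]\leq C .
\end{equation}
By \eqref{equi} there is $\delta\leq\frac12$ such that every interval of length $2\delta$ carries mass at most $1/32$. Apply Lemma \ref{inter} on a time interval of length at most one, with $\varpi=1$ and $G=\zeta F$. We have $\int|S|\,d\xi\leq\zeta(2\N_0+\rho_1)$, and $\zeta(x')\leq2\zeta(x)$ for $|x-x'|<\delta$. Therefore
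\[
\iint\zeta^2\iint|\xi_1-\xi_{*1}|FF_*\leq C+\frac18\iint\zeta^2\N_0 .
\]
Together with \eqref{QD} and \eqref{H2} this gives $\iint\zeta^2\N_0\leq C+\frac12\iint\zeta^2\N_0$, which proves \eqref{count}.

Next we find $T_0\geq1$ such that, for $\varepsilon_0\leq1/T_0$ and all $x$ and $a$,
\begin{equation}\label{damp}
P(x):=\int_s^{s+T_0}n(\tau,x+a\tau,a)\,d\tau\geq1\qquad\text{if }[s,s+T_0]\subset[t_0,T].
\end{equation}
For $|a|\geq5R^2$ this follows from \eqref{Yline} and \eqref{Ybound}. Let $|a|\leq5R^2$. By \eqref{equi}, on an interval of length $R$ the particles with $|\xi_1-a|$ small carry mass at most $\frac12$. Hence the mean of $P$ over such an interval is at least $cT_0$. To bound the oscillation of $P$ on this interval, multiply \eqref{para} by $\operatorname{sgn}(\xi_1-a)$ and integrate in $\xi$. By \eqref{QD}, \eqref{count} and \eqref{H2}, the oscillation is at most $C+C\sqrt{T_0}$, with $C$ independent of $T_0$. So \eqref{damp} holds for large $T_0$, which is now fixed.

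We will use the following consequence of \eqref{Yline}. If $Z\geq0$, $S\geq0$ and $Z'+nZ\leq S$ along a line ending at $(t_1,x_1)$, then
\begin{equation}\label{Duh}
Z(t_1)\leq e^{-\int_s^{t_1}n}Z(s)+\int_s^{t_1}\phi S\,d\tau .
\end{equation}

\begin{lemma}\label{abstract}
Let $Z(t,x,\xi)\geq0$ be bounded. Suppose that, for every $\Lambda\geq1$,
\[
(\T+n)Z\leq B\Lambda^2+\|Z(t)\|_{\infty,0}\Big(\frac1{4T_0}+Bn_\Lambda\Big),
\]
where $n$ and $n_\Lambda$ are evaluated at $a=\xi_1$. If $\varepsilon_0$ is small in terms of $B$, then $Z\leq C(B)(1+\|Z(t_0)\|_{\infty,0})$.
\end{lemma}

\begin{proof}
We have $\T(\zeta F_\Lambda)\leq\zeta(|Q|+|\xi_1|F_\Lambda)$. For $t_1-s\leq T_0$, Lemma \ref{trace}, \eqref{equi}, \eqref{QD} and \eqref{count} give, along every line,
\[
\int_s^{t_1}\phi n_\Lambda\,d\tau\leq C\epsilon(\Lambda)+C\Big(\varepsilon_0T_0+\int_s^{t_1}\mathcal D\Big)^{1/2}.
\]
Choose $\Lambda$ large and $\varepsilon_0$ small. Split $[t_0,T]$ into intervals on which $\int\mathcal D$ is so small that the right side is at most $1/(4B)$. By \eqref{H2}, their number is bounded independently of $T$.

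Let $I$ be one of these intervals, with left endpoint $t'$, and let $Z_I=\sup_I\|Z\|_{\infty,0}$. Use \eqref{Duh} with $s=\max(t',t_1-T_0)$, together with \eqref{damp}. This gives
\[
Z_I\leq\|Z(t')\|_{\infty,0}+B\Lambda^2T_0+(e^{-1}+\tfrac12)Z_I .
\]
Since $e^{-1}+\frac12<1$, the lemma follows by iteration over the intervals.
\end{proof}

\subsection{Marginals and moments}
Put
\[
h_k(t,x,a)=\int_{\xi_1=a}\jx^kF\,d\xi_2d\xi_3,\qquad H_k=\sup h_k,\qquad Z_k=\sup_{t,x}\int_x^{x+1}\rho_k+[\N_k].
\]
These quantities are finite, and $Z_0\leq C$. By \eqref{Qplane} and \eqref{bath},
\[
(\T+n)h_0\leq C\rho^2\leq C\Lambda^2+Cn_\Lambda\sup h_0(t).
\]
Lemma \ref{abstract} gives $H_0\leq C$. For $k\geq k_0$ we claim that
\begin{equation}\label{three}
H_k\leq C(1+Z_k),\qquad Z_k\leq C(1+[b_k]),\qquad [b_k]\leq C(H_{k-1}+Z_{k-1}).
\end{equation}
We use $\int\jx^kQ^+d\xi\leq C\N_k$, valid for all $k\geq0$, and
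\begin{equation}\label{phiF}
(\T+\tfrac34\nu_F)(\phi F)\leq\phi Q^+ .
\end{equation}
Fix $(t_1,x_1)$ and let $s=\max(t_0,t_1-T_0)$.

\emph{First inequality.} Apply Lemma \ref{trace} to $\phi\jx^kF$ and use \eqref{bath}. This gives $\int_s^{t_1}\phi\rho_k^2\leq CH_kZ_k$ along every line. The same bound with $k=0$ reads $\int_s^{t_1}\phi\rho^2\leq C$. Since $(\T+n)h_k\leq C\rho\rho_k$, \eqref{Duh} and \eqref{damp} yield $H_k\leq C+e^{-1}H_k+C(H_kZ_k)^{1/2}$.

\emph{Second inequality.} Let $m(t)=\int\phi\rho_k\,dx$ and $\mathcal M=\sup_{t,y}\int e^{-|Y(t,x)-y|/4}\rho_k\,dx$. By \eqref{phiF} and \eqref{Povzner}, $m'+\frac58\int\phi\N_k\leq C\int\phi b_k$. Hence
\[
m(t_1)+\frac58\int_s^{t_1}\!\!\int\phi\N_k\leq m(s)+C[b_k].
\]
If $s=t_0$, this bounds $m(t_1)$ by $C+C[b_k]$. Otherwise \eqref{phiF}, \eqref{damp} and \eqref{Povzner} give
\[
m(t_1)\leq e^{-3/4}m(s)+\frac18\int_s^{t_1}\!\!\int\phi\N_k+C[b_k]\leq\Big(e^{-3/4}+\frac15\Big)\mathcal M+C[b_k].
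\]
So $\mathcal M\leq C(1+[b_k])$, and the bound for $Z_k$ follows.

\emph{Third inequality.} We have $\varpi_k\leq\jx^{k-1}\langle\xi_*\rangle^2$. The part of $b_k$ with $|\xi_1-\xi_{*1}|\leq1$ is therefore at most $2H_{k-1}\rho_2$. For the other part, apply Lemma \ref{inter} with $\varpi=\varpi_k$, $G=\phi F$ and $\delta=\infty$. Since $|S|\leq\phi(Q^++2\nu_FF)$ and $\int\phi\rho_2\,dx\leq C$, its right side is at most $CZ_{k-1}$. This proves \eqref{three}.

For every $\epsilon>0$ we have $H_{k-1}+Z_{k-1}\leq\epsilon(H_k+Z_k)+C_\epsilon(H_0+Z_0)$. Hence \eqref{three} gives $H_k\leq C$, and so $\rho_k\leq\pi H_{k+2}\leq C$, for all $k$.

\medskip\noindent{\it Proof of Proposition \ref{uniform}:}
By \eqref{Q2}, the Cauchy--Schwarz inequality and \eqref{bath},
\[
Q^+\leq C\Lambda^2+C\|F(t)\|_{\infty,0}\int\jx^2F_\Lambda\,d\xi\leq C\Lambda^2+C\|F(t)\|_{\infty,0}\,\rho_4^{1/2}(H_0n_\Lambda)^{1/4}.
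\]
After Young's inequality, Lemma \ref{abstract} applies to $Z=F$ and gives $F\leq C$. Then $\jx^kQ^+\leq C\rho_{2k+2}\leq C$ by \eqref{Q2}. Finally \eqref{Duh} and \eqref{damp} bound $\jx^kF$. \qed

\section{Relative entropy estimates}\label{sec.ent}

\subsection{The entropy identity}
Let $F$ be a solution with data \eqref{data}. Barred functions are evaluated at $y=Y(t,x)$. Put $f=F/\bar F$, $F^\circ=f\bar M=e^{-\hat\psi}F$, and
\[
\E(t)=\iint\bar\theta\,\eta(F|\bar F)\,d\xi dx,\qquad \wt D=\frac12\int\eta(ff_*|f'f'_*)\,\bar F\bar F_*\,d\Omega .
\]
Since $\eta(a|b)\geq(\sqrt a-\sqrt b)^2$ and $|\hat\psi|\leq\min(1,Cr_1\jx^N)$,
\begin{equation}\label{DD}
D(F^\circ)\leq C\wt D,\qquad D(F)\leq C\wt D+Ct^{-1}\rho_N^2 .
\end{equation}

\begin{lemma}\label{identity}
In the sense of distributions,
\begin{equation}\label{locent}
\partial_t\int\bar\theta\eta(F|\bar F)\,d\xi+\partial_x\int\xi_1\bar\theta\eta(F|\bar F)\,d\xi+\bar\theta\wt D=I_1+I_2,
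\end{equation}
where $I_1=-\bar\theta\int(F-\bar F)\mathcal R\,d\xi$ and
\begin{align*}
I_2={}&\int\eta(F|\bar F)(\bar\theta_t+\ell[F]\bar\theta_y)\,d\xi-\bar\theta\int(F-\bar F)\,\ell[F-\bar M]\,\partial_y\log\bar F\,d\xi\\
&+\frac{\bar\theta}2\int(e^{\Delta\hat\psi}-1)(F-\bar F)(F_*-\bar F_*)\,d\Omega .
\end{align*}
Moreover, $\E$ is finite and absolutely continuous, and $\E'+\int\bar\theta\wt D\,dx=\int(I_1+I_2)\,dx$.
\end{lemma}

\begin{proof}
Along a characteristic, $F$ is $e^{-\int\nu_F}$ times a nondecreasing absolutely continuous function. Hence $F\log F$ is absolutely continuous, with derivative $Q(F,F)(1+\log F)$. Every term in this identity except $Q^+(F,F)\log^-F$ is locally integrable in $(t,x)$ with values in $L^1_\xi$. That term has a sign, so it is integrable too. This justifies the usual changes of variables.

By Lemma \ref{residual},
\[
\T\eta(F|\bar F)=Q(F,F)\log f-(F-\bar F)\big(Q(\bar F,\bar F)/\bar F+\mathcal R+\ell[F-\bar M]\partial_y\log\bar F\big).
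\]
The two collision terms integrate in $\xi$ to $\frac12\int\big(ff_*\log\frac{f'f'_*}{ff_*}-\Delta f\big)\bar F\bar F_*\,d\Omega$. The bracket equals
\[
-\eta(ff_*|f'f'_*)+(f'-1)(f'_*-1)-(f-1)(f_*-1).
\]
Exchange primed and unprimed variables in the middle term and use $\bar F'\bar F'_*=e^{\Delta\hat\psi}\bar F\bar F_*$. This gives \eqref{locent}.

Now test \eqref{locent} with $\varphi=e^{-|x|/L}$. By \eqref{data} and \eqref{nonvac} below, $|Y|\geq c|x|-C$ at time $t_0$, and hence on bounded time intervals. So $I_1+I_2=O(r_1)$ is integrable in $x$. Splitting at $|\xi|=\sqrt L$ bounds the flux term by $CL^{-1/2}\iint\varphi\bar\theta\eta+C/L$. Gronwall's inequality and the limit $L\to\infty$ prove the last assertion.
\end{proof}

We record three elementary bounds. Let $d^2=\int(\sqrt F-\sqrt{\bar F})^2d\xi\leq\int\eta(F|\bar F)\,d\xi$. Since $\int\bar F\,d\xi\geq c$,
\begin{equation}\label{nonvac}
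1\leq C(\rho+d^2),
\end{equation}
and the same holds with $\bar M$ in place of $\bar F$. As $\rho\,dx=dy$, it follows that
\begin{equation}\label{xy}
\int g(Y)\,dx\leq C\|g\|_{L^1}+C\E\sup g\qquad\text{for }g\geq0 .
\end{equation}
Young's inequality $ag\leq\eta(a|b)+b(e^g-1)$ gives $\int F(\jx^2+\log^+F)\leq C+C\int\eta(F|\bar F)$. It also gives
\begin{equation}\label{tri}
\eta(a|b_1)\leq2\eta(a|b_2)+b_2(e^g+e^{-g}-2),\qquad g=\log(b_2/b_1).
\end{equation}
In particular $\E(t_0)\leq C(1+E_0)$.

\subsection{The a priori assumption}
Fix an integer $k_1\geq k_0$ that is large in terms of $N$. Let $K\geq1+E_0$ be a constant, to be chosen in Section \ref{sec.end}. We assume that
\begin{equation}\label{apriori}
\sup_{[t_0,T]}\E+\int_{t_0}^T\!\!\int\wt D\,dxdt\leq K,\qquad \sup_{[t_0,T]}\|F\|_{\infty,k_1}\leq t_0^{1/4}.
\end{equation}
From now on $C$ and $c$ depend only on $\mathcal K$, while $C_K$ may also depend on $K$ and $(B_k)$. No constant depends on $t_0$ or $T$, and $t_0$ is large in terms of all of them.

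By \eqref{DD} and the bounds above, \eqref{H1} and \eqref{H2} hold with $R=CK$ and $\varepsilon_0=Ct_0^{-1/2}$. Proposition \ref{uniform} gives
\begin{equation}\label{sup}
\sup_{[t_0,T]}\|F\|_{\infty,k}\leq C_{K,k}\qquad\text{for all }k .
\end{equation}
Consequently $|I_1|+|I_2|\leq C_Kr_1d$. By \eqref{xy}, at all times,
\begin{equation}\label{crude}
\int(|I_1|+|I_2|)\,dx\leq C_Kt^{-1/4}.
\end{equation}

\begin{lemma}\label{relax}
For every $\varepsilon>0$ and $k$ there is $T_1$, depending only on $\varepsilon$, $k$, $\mathcal K$, $K$ and $(B_k)$, with the following property. If $[t-T_1,t]\subset[t_0,T]$ and $\int_{t-T_1}^t\int\wt D\leq1/T_1$, then $\|F(t)-\bar M(t)\|_{\infty,k}\leq\varepsilon$.
\end{lemma}

\begin{proof}
By \eqref{sup} it suffices to treat $k=0$. If the claim fails, there are solutions $F_j$ and patterns satisfying the hypotheses with $T_1=j$, and points $(t_j,x_j,\xi_j)$ at which $|F_j-\bar M_j|>\varepsilon$. Then $t_j\geq j$, and $\xi_j$ is bounded by \eqref{sup}. Translate $(t_j,x_j)$ to the origin and pass to a subsequence. By \eqref{Ubar}, $\bar M_j$ and $\bar F_j$ converge, locally uniformly in $\{t\leq0\}$, to a constant Maxwellian $M_\infty$. By \eqref{DD} and \eqref{QD}, $D(F_j)$ and $\int|Q(F_j,F_j)|\,d\xi$ tend to zero in $L^1_{\rm loc}$. So the weak-$*$ limit $F_\infty$ solves $\T F_\infty=0$.

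\emph{Strong convergence.} The sequences $F_j$ and $\T F_j$ are bounded in $L^2_{\rm loc}$, so velocity averages are compact \cite{GLPS}. Along a subsequence and for almost every $(t,x)$, we thus have $F_j\rightharpoonup F_\infty$ in $\xi$ and $D(F_j)\to0$. At such a point, $\nu_{F_j}$ and $Q^+(F_j,F_j)$ converge pointwise by Lemma \ref{lemQ}, while $Q(F_j,F_j)\to0$ in $L^1_\xi$. Hence $F_j\to F_\infty$ in $L^1_\xi$. (If $F_\infty=0$ there, this follows from $F_j\geq0$.) By (F1), $F_\infty(t,x,\cdot)$ is a Maxwellian or zero.

\emph{Identification of the limit.} The function $G=F_\infty-M_\infty$ solves $\T G=0$. By \eqref{apriori} and \eqref{sup}, $\jx^4G(t)\in L^2_{x,\xi}$. Since $F_\infty$ is a Maxwellian or zero and obeys \eqref{sup}, we have $\|G\|_{L^2_\xi}\leq C_K\sum_\chi|\int\chi G\,d\xi|$. Velocity averages of free transport tend to zero in $L^2_x$ as $t\to-\infty$. This is clear for smooth compactly supported data and extends by density. As $\|G(t)\|_{L^2_{x,\xi}}$ is constant, $G=0$.

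\emph{Pointwise convergence.} Let $G_j=F_j-M_\infty$, so that $\T|G_j|\leq|Q(F_j,F_j)|$. Fix an integer $m$. Apply Lemma \ref{trace} to $|G_j|$ times a cutoff in $(t,x)$. Along the backward characteristic through $(0,0,\xi_j)$ we obtain
\[
\int_{-mT_0}^0\int|\xi_1-\xi_{j,1}||G_j|\,d\xi d\tau\to0 .
\]
By \eqref{sup}, it follows that $\int_{-mT_0}^0\|\jx^3G_j\|_{L^2_\xi}\,d\tau\to0$ along this segment. Now
\[
(\T+\nu_{F_j})G_j=Q^+(F_j+M_\infty,G_j)-\nu_{G_j}M_\infty .
\]
By \eqref{Q2} and \eqref{damp}, $\limsup_j|G_j(0,0,\xi_j)|\leq C_Ke^{-m}$. For large $m$ this is a contradiction.
\end{proof}

Fix $\varepsilon_1>0$, small in terms of $\mathcal K$, and divide $[t_0,T]$ into unit intervals, the last one possibly shorter. By Lemma \ref{relax} and \eqref{apriori},
\begin{equation}\label{good}
\|F(t)-\bar M(t)\|_{\infty,k_1}\leq\varepsilon_1
\end{equation}
holds throughout all but $C_K$ of them. Let $\G$ be the union of the closed intervals on which it holds. Then $\G$ has at most $C_K$ components, and $|[t_0,T]\setminus\G|\leq C_K$.

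\subsection{The estimate at good times}
For $t\in\G$, let $M=M_U$ be the Maxwellian with the same five moments as $F$. Set
\[
V=U-\bar U=(\wt v,\wt u,\wt\theta),\qquad G=F^\circ-M,\qquad \gamma=D(F^\circ)^{1/2}+r_1|V|+r_2 .
\]
In the same way $\wt p=p-\bar p$, and likewise for other macroscopic quantities. At these times $dx$ and $dy$ are comparable, $|V|\leq C\varepsilon_1$ and $\gamma\leq C$. Also $|V|\leq C(d+r_2)$, so that $\|V\|^2\leq C(1+\E)$.

\begin{lemma}\label{micro}
On $\G$ one has $\int\jx^N|G|\,d\xi\leq C\gamma$ and $\int\jx^N\eta(F^\circ|M)\,d\xi\leq C\gamma^{7/4}$.
\end{lemma}

\begin{proof}
Let $M_1=M_{U_1}$ minimize $\|\sqrt{F^\circ}-\sqrt{M_1}\|_{L^2}$ over $U_1$ near $\bar U$, and write $\sqrt{F^\circ}=\sqrt{M_1}(1+g)$. Then $g$ is small in $L^2(M_1d\xi)$ and is orthogonal there to the collision invariants. We have
\[
D(F^\circ)=\int(\Delta g+g'g'_*-gg_*)^2M_1M_{1*}\,d\Omega,\qquad \int g^2g_*^2M_1M_{1*}\,d\Omega\leq2\int g^2M_1\int\jx g^2M_1 .
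\]
So (F1) gives $\int g^2M_1\leq CD(F^\circ)$. Compare the moments of $M_1$ and of $F=e^{\hat\psi}F^\circ$, using $\int\chi\psi\bar M=0$. This gives
\[
|U-U_1|\leq C\big(D(F^\circ)^{1/2}+r_1|U_1-\bar U|+r_1^2\big).
\]
Hence $\|\sqrt{F^\circ}-\sqrt M\|_{L^2}\leq C\gamma$. The first bound follows from \eqref{good} and the Cauchy--Schwarz inequality. Since $F^\circ\leq C$, we have $\eta(F^\circ|M)\leq C\jx^2(\sqrt{F^\circ}-\sqrt M)^2$. The second bound then follows from H\"older's inequality and \eqref{good}.
\end{proof}

\begin{lemma}\label{mainent}
On $\G$ one has $|I_1+I_2|\leq C(\gamma^2+t^{-1}|V|^2+r)$. Moreover,
\begin{equation}\label{energy}
\sup_{[t_0,T]}\E+\int_{t_0}^T\!\!\int\wt D\leq C(1+E_0)+C\int_\G\|\omega V\|^2dt+C_Kt_0^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
We have $F-\bar F=e^{\hat\psi}(M-\bar M+G)$. Up to terms of order $|V|^2$, the difference $M-\bar M$ is $\bar M$ times a combination of collision invariants with coefficients $O(|V|)$. Lemma \ref{residual} therefore gives
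\[
|I_1|\leq Cr|V|+Cr_2(|V|^2+\gamma).
\]
To estimate $I_2$ we use $\ell[\bar F-\bar M]=O(r_1^2\jx)$ and
\begin{equation}\label{split}
\eta(F|\bar F)=e^{\hat\psi}\big(\eta(M|\bar M)+G\log(M/\bar M)+\eta(F^\circ|M)\big).
\end{equation}
Expanding the three terms of $I_2$ and applying Lemma \ref{micro}, we find
\[
I_2=I^0+O\big(r_2|V|^2+r|V|+r_2\gamma+r_1|V|\gamma+r_1\gamma^{7/4}\big),
\]
where
\begin{align*}
I^0={}&\int\eta(M|\bar M)(\bar\theta_t+\ell[M]\bar\theta_y)-\bar\theta\int(M-\bar M)\,\ell[M-\bar M]\,\partial_y\log\bar M\\
&+\bar\theta\int\psi\,Q(M-\bar M,M-\bar M).
\end{align*}

The quantity $I^0$ can be computed exactly. By \eqref{NS}, at the cost of another error $O(r_2|V|^2)$, we may replace $\bar U_t$ by its value according to \eqref{Euler}. Then \eqref{CE} reads $L^*_{\bar M}\psi=\bar\T\log\bar M$. Also $Q(M-\bar M,M-\bar M)=-L_{\bar M}(M-\bar M)$. Hence
\[
I^0=\int(\partial_t+\ell[M]\partial_y)\big[\bar\theta\eta(M|\bar M)\big]\,d\xi,
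\]
where only the barred variables are differentiated. With $\Psi(z)=z-1-\log z$, Gaussian integration gives
\begin{equation}\label{Gauss}
v\int\bar\theta\eta(M|\bar M)=\frac{|\wt u|^2}2+\bar\theta\Psi\Big(\frac v{\bar v}\Big)+\frac32\bar\theta\Psi\Big(\frac\theta{\bar\theta}\Big),\qquad
\int(\xi_1-u_1)\bar\theta\eta(M|\bar M)=\wt p\,\wt u_1 .
\end{equation}
Differentiate these in the barred variables, use \eqref{Euler}, and recall that $\ell[M]=(\xi_1-u_1)/v$. We obtain
\[
I^0=-\frac{\bar p\,\bar u_{1y}}v\Big(\Psi\Big(\frac p{\bar p}\Big)+\frac53\Psi\Big(\frac v{\bar v}\Big)\Big).
\]
By \eqref{Ubar}, $|I^0|\leq Ct^{-1}|V|^2$ and $I^0\leq C\omega^2|V|^2$.

The first assertion now follows from Young's inequality. So does the bound
\[
I_1+I_2\leq\tfrac12\bar\theta\wt D+C\big(\omega^2|V|^2+r|V|+r_2^2\big)\qquad\text{on }\G,
\]
in view of \eqref{DD}. Here $\int(r|V|+r_2^2)\,dy\leq C_Kt^{-5/4}$. Outside $\G$ we use \eqref{crude}. Lemma \ref{identity} then gives \eqref{energy}.
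\end{proof}

\section{Weighted macroscopic estimates}\label{sec.macro}

It remains to bound $\int_\G\|\omega V\|^2dt$ by a constant that does not depend on $K$. For $\tau\geq t_0$ we put
\[
\G_\tau=\G\cap[\tau,2\tau],\qquad W=(t+y^2)^{-1},\qquad \Gamma=\|\gamma\|+t^{-1/2}\|V\| .
\]
By \eqref{DD} and \eqref{apriori}, $\int_{\G_\tau}\Gamma^2dt\leq C_K$. The letter $q$ denotes any smooth function of $(\bar U,V)$ that vanishes to second order at $V=0$.

\subsection{Moment equations}
On each component of $\G$, the map $(t,x)\mapsto(t,Y)$ is bi-Lipschitz. In the variables $(t,y)$ we have, in the sense of distributions,
\begin{equation}\label{Lag}
v_t=u_{1y},\qquad \partial_t(vF)+\partial_y\big((\xi_1-u_1)F\big)=vQ(F,F).
\end{equation}
By Lemma \ref{residual} and \eqref{NS}, the barred quantities satisfy the second equation up to $O(r_2\jx^N\bar F)$. Let
\[
\Pi_i=\int A_i(U)F\,d\xi,\qquad \bar\Pi_i=\int A_i(\bar U)\psi\bar M\,d\xi,\qquad E=\tfrac32\theta+\tfrac12|u|^2 .
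\]
Lemma \ref{micro} gives $\wt\Pi_i=O(\gamma)$. For $i\geq1$, $\bar\Pi_i=O(t^{-1})$ and $\partial_y\bar\Pi_i=O(r)$. The conservation laws and \eqref{NS} give
\begin{equation}\label{cons}
\begin{gathered}
\wt v_t-\wt u_{1y}=O(r),\qquad \wt u_{it}+(\wt p\,\delta_{1i}+\wt\Pi_i)_y=O(r),\\
\wt E_t+\big(pu_1-\bar p\bar u_1+O(\gamma)\big)_y=O(r).
\end{gathered}
\end{equation}
The exact energy flux is $pu_1+\sum_{i\geq1}\Pi_iu_i+\Pi_0$. For $e=\wt E-\bar u\cdot\wt u=\frac32\wt\theta+\frac12|\wt u|^2$ we therefore get
\begin{equation}\label{eeq}
e_t+\bar p\,\wt u_{1y}+\Big(\wt p\,\wt u_1+\sum_{i\geq1}\Pi_i\wt u_i+\wt\Pi_0\Big)_y=-\bar u_{1y}(\wt p+\wt\Pi_1)+O(r).
\end{equation}

We also need weak forms of the laws of Fourier and Newton. With $\alpha_i=\alpha_i(\bar U)$, put
\[
m_i=\int\alpha_i(vF-\bar v\bar F)\,d\xi,\qquad l_i=\int\alpha_i\big((\xi_1-u_1)F-(\xi_1-\bar u_1)\bar F\big)d\xi .
\]
Write $V_0=\wt\theta$ and $V_i=\wt u_i$ for $i\geq1$. Insert $F=e^{\hat\psi}(M+G)$, linearize $M$ at $\bar M$, and use the orthogonality properties of the $\alpha_i$. This gives
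\begin{equation}\label{ml}
m_i=q+O(\gamma),\qquad l_i=-\kappa_i(\bar U)V_i+q+O(\gamma),\qquad \|m_i\|\leq C_K,
\end{equation}
where $\kappa_0=\kappa(\bar\theta)/\bar v$ and $\kappa_i=-\bar\theta^{-1}\int\alpha_iA_i\bar M>0$ for $i\geq1$. We claim that
\begin{equation}\label{law}
\wt\Pi_i=\partial_tm_i+\partial_yl_i+\Theta_y\,\mathbf b_i(\Theta)\cdot V+O\big(|V|\gamma+\gamma^2+t^{-1}|V|+r_2\big)
\end{equation}
for some smooth vector functions $\mathbf b_i$.

To see this, test the difference of \eqref{Lag} and its barred version with $\alpha_i$. Up to the stated error, the terms containing $G$ contribute $\bar v\int\alpha_iL_{\bar M}G=\int A_i(\bar U)G$ to $\partial_tm_i+\partial_yl_i$. They contribute the same integral to $\wt\Pi_i$. Up to $O(r_2)$, the terms without $G$ form a smooth function of $(\bar U,\bar U_t,\bar U_y,V)$. This function vanishes when $V=0$. It also vanishes when $\bar U_t=\bar U_y=0$, because $Q(M,M)=0$ and $\int A_i(U)M=0$. Now Taylor's formula gives \eqref{law}, since
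\[
|\bar U_t|+\big|\bar U_y-\Theta_y(p_*^{-1},0,1)\big|+|\Theta_y|\,\big|\bar U-(\Theta/p_*,0,\Theta)\big|\leq Ct^{-1}.
\]

The values of $\mathbf b_i$ will not matter. We only use the symmetries $\xi_2\to-\xi_2$ and $\xi_3\to-\xi_3$. They show that $\mathbf b_0\cdot V$ involves only $\wt v,\wt u_1,\wt\theta$, and that $\mathbf b_i\cdot V$ involves only $\wt u_i$ for $i=2,3$.

\subsection{Macroscopic dissipation}
Let $\J=(1-\partial_y^2)^{-1}$, which is convolution with $\frac12e^{-|y|}$. Define
\begin{equation}\label{sharp}
(g,h)_\sharp=(g_y,\partial_y\J h)=\frac14\iint e^{-|y-y'|}\big(g(y)-g(y')\big)\big(h(y)-h(y')\big)\,dydy' .
\end{equation}
The associated seminorm satisfies $\|g\|_\sharp\leq\|g\|$ and $\|\partial_y\J g\|+\|g-\J g\|\leq2\|g\|_\sharp$. The next proof uses compensating functionals, following Kawashima \cite{Ka}.

\begin{lemma}\label{hypo}
One has $\int_{\G_\tau}\|V\|^2_\sharp\,dt\leq C_K$, and $\|V\|_{L^4}^4\leq C_K\|V\|_\sharp$ on $\G$.
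\end{lemma}

\begin{proof}
The double integral in \eqref{sharp} and the bound $|\bar U_y|\leq Ct^{-1/2}$ give
\[
\|q\|_\sharp\leq C\varepsilon_1\|V\|_\sharp+C\Gamma,\qquad (\kappa_iV_i,V_i)_\sharp\geq c\|V_i\|_\sharp^2-C\Gamma\|V\|_\sharp .
\]
Let $X_0=\frac23e$ and $X_i=\wt u_i$ for $i\geq1$, so that $X_i=V_i+q$. By \eqref{cons} and \eqref{eeq}, $\partial_tX_i=\partial_yg+h$ with $\|g\|_\sharp+\|h\|\leq C(\|V\|_\sharp+\Gamma)$. Put $\mathcal B=(\varepsilon_1\|V\|_\sharp+\Gamma)(\|V\|_\sharp+\Gamma)$. Then \eqref{ml} and \eqref{law} give
\[
\frac d{dt}\sum_{i=0}^3(m_i,\partial_y\J X_i)\geq c\|(\wt u,\wt\theta)\|^2_\sharp-C\mathcal B .
\]
Since $\wt p=(\wt\theta-\bar p\,\wt v)/\bar v+q$, the first two equations of \eqref{cons} give
\[
\frac d{dt}(\wt u_1,\partial_y\J\wt v)\geq c\|\wt v\|^2_\sharp-C\|(\wt u,\wt\theta)\|_\sharp^2-C\mathcal B .
\]
Both functionals are bounded by $C_K$. Add a small multiple of the second inequality to the first, use that $\varepsilon_1$ is small, and integrate over each component of $\G_\tau$. This proves the first bound. The second follows from $V=\J V+(V-\J V)$ and $\|\J V\|_{L^\infty}^2\leq C\|V\|\|V\|_\sharp$.
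\end{proof}

\subsection{The acoustic modes}
Let $\mathsf a=|\wt p|+|\wt u_1|$.

\begin{lemma}\label{acoustic}
One has $\int_{\G_\tau}\|W^{1/2}\mathsf a\|^2dt\leq C_K\tau^{-1/4}$.
\end{lemma}

\begin{proof}
Let $X=(\wt v,\wt u_1,\wt E)$ and $\hat X=\J X=(\hat v,\hat u,\hat E)$. Let $\hat p=\mathbf n\cdot\hat X$, where $\mathbf n=\bar v^{-1}(-\bar p,-\frac23\bar u_1,\frac23)$ is the gradient of the pressure in the conserved variables. Apply $\J$ to \eqref{cons}. Its commutator with a smooth function of $\bar U$ has norm $O(t^{-1/2})$ on $L^2$. Hence
\[
\hat X_t+\partial_y\big((-\hat u,\ \hat p,\ \bar p\hat u+\bar u_1\hat p)+g\big)=O(\J r),\qquad \|g\|\leq C(\|V\|_{L^4}^2+\Gamma).
\]
It follows that
\begin{align*}
\hat u_t+\hat p_y&=-\partial_yg_2+O(\J r),\\
\hat p_t+\frac{5\bar p}{3\bar v}\hat u_y&=-\mathbf n\cdot g_y+O\big(r_1(|\hat u|+|\hat p|)+t^{-1}|\hat X|+\J r\big).
\end{align*}
Put
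\[
\varrho(y)=\frac{\sqrt\tau}{\tau+y^2}+\frac\tau{\tau^2+y^2},\qquad \varphi(y)=\exp\Big(C_3\int_{-\infty}^y\varrho\Big).
\]
Then $\varphi$ is bounded, and $r_1\leq C\varrho$ for $t\in[\tau,2\tau]$. When we differentiate $\int\varphi\hat p\hat u$ in time, integration by parts produces the term $\frac12C_3\int\varrho\varphi(\hat p^2+\frac{5\bar p}{3\bar v}\hat u^2)$. For large $C_3$ it dominates all terms of size $r_1\varphi(\hat p^2+\hat u^2)$. We obtain
\[
\int\varrho(\hat p^2+\hat u^2)\,dy\leq\frac d{dt}\int\varphi\hat p\hat u\,dy+C\|g\|(\|V\|_\sharp+\Gamma)+C_Kt^{-1}.
\]
By Lemma \ref{hypo}, the integral of the right side over $\G_\tau$ is at most $C_K\tau^{1/4}$. Finally,
\[
\mathsf a\leq|\hat p|+|\hat u|+C|X-\hat X|+C|V|^2,\qquad W\leq C\min(\tau^{-1/2}\varrho,\ \tau^{-1}).
\]
A second application of Lemma \ref{hypo} finishes the proof.
\end{proof}

\subsection{The entropy and shear modes}
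Let
\[
\mathfrak h=v\int\bar\theta\eta(F|\bar F)\,d\xi,\qquad \beta=\frac\Theta{\bar\theta},\qquad w_0=\beta(e+\bar p\,\wt v-\mathfrak h),\qquad w_2=\wt u_2,\qquad w_3=\wt u_3 .
\]
Subtracting $\mathfrak h$ removes the quadratic acoustic flux from \eqref{eeq}. The factor $\beta$ removes the linear source in the fans. By \eqref{split}, $\mathfrak h=O(|V|^2+\gamma)$. Since $\bar p\,\wt v=\wt\theta-v\wt p$,
\begin{equation}\label{w0}
w_0=\tfrac52\beta\wt\theta+O(\mathsf a+|V|^2+\gamma).
\end{equation}

\begin{lemma}\label{diffusive}
On $\G$, each $w\in\{w_0,w_2,w_3\}$ satisfies
\begin{equation}\label{weq}
w_t+J_y=S,\qquad J=m_t+\big(g-a(z)w\big)_y+t^{-1/2}b(z)w+h .
\end{equation}
Here $z=y/\sqrt t$, the functions $a$ and $b$ are smooth, $c\leq a\leq C$, and $|a'|+|b|+|b'|\leq Ce^{-cz^2}$. Moreover $|J|\leq C\gamma$, $|m|\leq C$, $\|m\|\leq C_K$, and
\begin{align*}
|S|&\leq C\big(\omega^2\mathsf a+t^{-1}|V|^2+\gamma^2+\wt D+r\big),\\
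|g|&\leq C\big(\mathsf a+|V|^2+\gamma+\mathbf 1_{|y|\geq c_2t}|V|\big),\\
|h|&\leq C\big(\omega\mathsf a+|V|\gamma+\gamma^{7/4}+t^{-1}|V|+r_2\big).
\end{align*}
\end{lemma}

\begin{proof}
For $w_2$ and $w_3$ this is the content of \eqref{cons}, \eqref{ml} and \eqref{law}. For $w_0$, write \eqref{locent} in the variables $(t,y)$ and use \eqref{split} and \eqref{Gauss}:
\[
\mathfrak h_t+\big(\wt p\,\wt u_1+O(|V|\gamma+\gamma^{7/4})\big)_y=v(I_1+I_2-\bar\theta\wt D).
\]
Combine this with \eqref{eeq} and the equation for $\wt v$. We get $\partial_tw_0+J_y=S$, where $J=O(\gamma)$,
\[
J=\beta\wt\Pi_0+O(|V|\gamma+\gamma^{7/4}+t^{-1}|V|),
\]
and
\[
S=\frac{\beta_t}\beta w_0+\frac{\beta_y}\beta J+\beta\big(\bar p_t\wt v-\bar u_{1y}(\wt p+\wt\Pi_1)\big)+\beta v(\bar\theta\wt D-I_1-I_2)+O(r).
\]
For $|y|\leq c_2t$ we have $\beta=1$, $\bar p_t=0$ and $\bar u_{1y}=O(\omega^2)$. For $|y|\geq c_2t$ we have $\beta_y=O(t^{-1}\mathbf 1_{|y|\leq C_2t}+r)$ and, by \eqref{NS},
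\[
\frac{\beta_t}\beta=\frac{2\bar u_{1y}}{3\bar v}+O(r),\qquad \bar p_t=-\frac{5\bar p\,\bar u_{1y}}{3\bar v}+O(r).
\]
In this second region the terms linear in $V$ cancel, because
\[
\frac2{3\bar v}\Big(\frac32\wt\theta+\bar p\,\wt v\Big)-\frac{5\bar p}{3\bar v}\wt v-\wt p=O(|V|^2).
\]
With Lemma \ref{mainent}, this gives the bound for $S$.

The expression for $J$ follows from \eqref{ml}, \eqref{law} and \eqref{w0}, with $m=\beta m_0$ and $a=2p_*\kappa(\Theta)/(5\Theta)$. The coefficient $\frac25\kappa_0(\bar U)$ differs from $a$ only where $|y|\geq c_2t$, which accounts for the last term in the bound for $g$.
\end{proof}

The following weight replaces the smallness of the contact wave.

\begin{lemma}\label{weight}
For $a$ and $b$ as above there is a Lipschitz function $\mathsf W(t,y)$ such that $cW\leq\mathsf W\leq CW$, $\sqrt t\,|\mathsf W_y|+t|\mathsf W_t|\leq CW$, and, in the sense of distributions,
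\[
\mathsf W_t+(a\mathsf W_y)_y+t^{-1/2}(b\mathsf W)_y\leq0 .
\]
\end{lemma}

\begin{proof}
For $\mathsf W=t^{-1}\mathsf w(z)$ the inequality becomes
\[
(a\mathsf w'+b\mathsf w)'-\tfrac z2\mathsf w'-\mathsf w\leq0 .
\]
On $|z|\leq z_0$ take $\mathsf w(z)=\exp\int_0^z(s/2-b(s))a(s)^{-1}ds$. The left side then equals $-\mathsf w/2$. On $\pm z\geq z_0$ take $\mathsf w=c_\pm(z^{-2}-|z|^{-3})$, with $c_\pm>0$ chosen to make $\mathsf w$ continuous. There the left side is $c_\pm(-\frac12|z|^{-3}+O(z^{-4}))$, which is negative for large $z_0$. Near $|z|=z_0$ the inner function increases with $|z|$ and the outer one decreases. So both jumps of $\mathsf w'$ are negative.
\end{proof}

\begin{proposition}\label{macro}
If $t_0$ is large, then $\int_\G\|\omega V\|^2dt\leq C(1+E_0)$.
\end{proposition}

\begin{proof}
Fix $w\in\{w_0,w_2,w_3\}$, with its weight $\mathsf W$. On each component of $\G$ we define a potential $\Phi$, up to a constant, by
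\[
\Phi_y=w,\qquad \Phi_t=-J+\int_0^yS\,dy' .
\]
Let $P(t)=\|\mathsf W^{1/2}\Phi\|$. We have $\|w\|^2\leq C(1+\E)$. So $P$ is finite by Hardy's inequality, and
\begin{equation}\label{Phi}
|\Phi|\leq C_K(1+P)W^{-1/4},\qquad \|W^{-1/2}(\mathsf W\Phi)_y\|\leq C_K(1+P)t^{-1/2}.
\end{equation}

\emph{Step 1. The first good time.} Let $t_1=\min\G$; if $\G$ is empty there is nothing to prove. We choose $\Phi(t_1,0)=0$. Since $t_1-t_0\leq C_K$, \eqref{crude} gives $\E(t_1)\leq\E(t_0)+C_Kt_0^{-1/4}$. By Hardy's inequality,
\begin{equation}\label{start}
P(t_1)^2\leq C(1+E_0).
\end{equation}

\emph{Step 2. The gaps.} Let $(t,t')$ be a gap between two components, so that $t'-t\leq C_K$. We choose $\Phi(t',0)=\Phi(t,0)$, and we claim that $|\Phi(t',y)-\Phi(t,y)|\leq C_K$ for all $y$.

The term $\beta\mathfrak h$ has $L^1$ norm at most $CK$. The rest of $w\,dy$ equals $\sum_ja_j\,\mathsf q_j\,dx$. Here the $\mathsf q_j$ are among the conserved densities $1$ and $\int\chi F\,d\xi$, and the $a_j$ are bounded functions of $(t,Y)$ with derivatives $O(r_1)$. This Eulerian density makes sense at all times. By \eqref{sup} it is bounded, and it obeys a balance law with a bounded flux and a source $O(C_Kr_1)$. By \eqref{xy} the source has $L^1_x$ norm at most $C_K$. By \eqref{Ybound}, the points with labels $0$ and $y$ move by at most $C_K$ between $t$ and $t'$. This proves the claim. Consequently
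\begin{equation}\label{gap}
P(t')\leq(1+C_Kt^{-1})P(t)+C_Kt^{-1/4}.
\end{equation}

\emph{Step 3. The components.} By \eqref{weq},
\[
(\Phi+m)_t=(a\Phi_y-g)_y-t^{-1/2}b\Phi_y-h+\int_0^yS\,dy' .
\]
Test this with $\mathsf W\Phi$, which is allowed since $\Phi_y\in L^\infty_tL^2_y$ and $\Phi_t\in L^1_tL^\infty_y$. By Lemma \ref{weight},
\begin{align*}
\frac d{dt}\int\mathsf W\Big(\frac{\Phi^2}2+\Phi m\Big)+\int a\mathsf Ww^2\leq{}&\int|(\mathsf W\Phi)_y||g|+\int\mathsf W|\Phi|\big(|h|+\|S\|_{L^1}\big)\\
&+\int|(\mathsf W\Phi)_t||m| .
\end{align*}
By \eqref{Phi}, the right side is at most $C_K(1+P)\mathfrak e(t)$, where
\[
\mathfrak e=t^{-1/2}\|W^{1/2}g\|+\int W^{3/4}|h|\,dy+t^{-1/4}\|S\|_{L^1}+t^{-1}\|\gamma\|+t^{-3/2}.
\]
Lemma \ref{diffusive} and H\"older's inequality give
\begin{align*}
\mathfrak e\leq C_K\Big(&t^{-1/2}\|W^{1/2}\mathsf a\|+t^{-1}\|V\|_{L^4}^2+t^{-3/4}\|\gamma\|+t^{-11/16}\|\gamma\|^{7/4}\\
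&+t^{-1/4}\big(\|\gamma\|^2+\|\wt D\|_{L^1}\big)+t^{-5/4}\Big).
\end{align*}
By Lemmas \ref{hypo} and \ref{acoustic}, $\int_{\G_\tau}\mathfrak e\,dt\leq C_K\tau^{-1/8}$. Summing over $\tau=2^jt_0$ gives $\int_\G\mathfrak e\,dt\leq C_Kt_0^{-1/8}$.

\emph{Step 4. Conclusion.} We have $|\int\mathsf W\Phi m|\leq C_Kt^{-1/2}P$, and there are at most $C_K$ components. So \eqref{start}, \eqref{gap} and Step 3 give
\[
\sup_\G P^2+\int_\G\|W^{1/2}w\|^2dt\leq C(1+E_0)+C_Kt_0^{-1/8}\big(1+\sup_\G P^2\big).
\]
For large $t_0$ the left side is therefore at most $C(1+E_0)$. By \eqref{w0} and the smallness of $|V|$,
\[
|V|\leq C(|w_0|+|w_2|+|w_3|+\mathsf a+\gamma).
\]
Since $\omega^2\leq CW$, the proposition follows from Lemma \ref{acoustic} and $\int_\G t^{-1}\|\gamma\|^2dt\leq C_K/t_0$.
\end{proof}

\section{Global existence and large time behavior}\label{sec.end}

\noindent{\it Proof of Theorem \ref{main}:}
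Under \eqref{apriori} and for large $t_0$, estimate \eqref{energy} and Proposition \ref{macro} give
\[
\sup_{[t_0,T]}\E+\int_{t_0}^T\!\!\int\wt D\leq C_4(1+E_0)+C_Kt_0^{-1/4}.
\]
Here $C_4\geq1$ depends only on $\mathcal K$, and we may assume that $\E(t_0)\leq C_4(1+E_0)$. Take $K=4C_4(1+E_0)$. Then choose $t_*$ so large that all previous requirements on $t_0$ hold for $t_0\geq t_*$, that the right side above is at most $K/2$, and that $B_{k_1}$ and the constant $C_{K,k_1}$ of \eqref{sup} are at most $\frac12t_*^{1/4}$.

By Lemmas \ref{local} and \ref{identity}, the solution exists and satisfies \eqref{apriori} on a short interval. Whenever \eqref{apriori} holds on $[t_0,T]$, it holds there with both right sides halved. The same two lemmas then extend the solution and \eqref{apriori} beyond $T$. Since $\|F\|_{\infty,k_0}$ stays bounded, the solution is global and \eqref{apriori} holds for all $T$. Uniqueness is part of Lemma \ref{local}.

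The bounds \eqref{bounds} follow from \eqref{sup}, \eqref{apriori}, \eqref{tri} and \eqref{xy}. Finally, $\int_{t_0}^\infty\int\wt D\leq K$. Hence, for every $\varepsilon$ and $k$, the hypothesis of Lemma \ref{relax} holds at all large times. This proves \eqref{conv}. \qed

\medskip\noindent{\it Proof of Corollary \ref{cor}:}
Let $\delta=|U_+-U_-|$ be small. The intermediate states are within $C\delta$ of $U_-$, so all four states lie in a fixed compact set $\mathcal K$. For $\pm y\geq0$,
\[
|\bar U(t,y)-U_\pm|\leq C\delta\big(\mathbf 1_{|y|\leq C_2t}+e^{-c_1y^2/t}\big).
\]
The initial mass coordinate $\int_0^x\int F_0$ is nonnegative for $x>0$ and nonpositive for $x<0$. We apply \eqref{tri}, and \eqref{xy} with $M_{U_\pm}$ in place of $\bar F$. This shows that the relative entropy of $F_0$ with respect to the pattern at time $t$ is at most $2E_0+C\delta^2(t+E_0)$.

Let $t_*$ be given by Theorem \ref{main} for the entropy bound $2E_0+1$. Choose $\delta_0$ so that $C\delta_0^2(t_*+E_0)\leq1$. The theorem then applies after a shift of time by $t_*$. The shift does not affect \eqref{conv}, since $|\bar U_t|\leq C/t$. \qed

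\section{Appendix}

\subsection{Estimates on the collision operator}
We use Carleman's representation \cite{Ca}:
\begin{equation}\label{Carleman}
Q^+(F,G)(\xi)=\frac1\pi\int\frac{F(\xi+a)}{|a|}\int_{b\perp a}G(\xi+b)\,db\,da .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemQ}]
For $\sigma\in\mathbb S^2$ put $F^\xi(\sigma)=\int_0^\infty F(\xi+s\sigma)s\,ds$. By the Cauchy--Schwarz inequality, $\|F^\xi\|_{L^2(\mathbb S^2)}\leq C\|\jx F\|_{L^2}$. In polar coordinates, \eqref{Carleman} is a multiple of the inner product of $F^\xi$ with the great circle transform of $G^\xi$. On spherical harmonics of degree $l$ this transform has eigenvalue $2\pi P_l(0)$, where $P_l$ is the Legendre polynomial. These eigenvalues tend to zero, so the transform is compact on $L^2(\mathbb S^2)$. Together with $\jx\leq\langle\xi'\rangle\langle\xi'_*\rangle$, this proves \eqref{Q2}. It also proves the last assertion, which is a form of Lions' compactness of the gain term \cite{Li}. By density, \eqref{Q2} shows that $Q^+(F,G)$ is continuous in $\xi$.

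Under $d\sigma$, the component $\xi_1'$ is uniformly distributed on an interval of length $|\xi-\xi_*|$. Hence, for $F,G\geq0$, the integral of $Q^+(F,G)$ over $\xi_1=a$ is at most $\int F\int G$. This holds for almost every $a$, and then for every $a$ by continuity and Fatou's lemma. Since $\jx^k\leq C_k(\langle\xi'\rangle^k+\langle\xi'_*\rangle^k)$, we obtain \eqref{Qplane}.

Inequality \eqref{Povzner} is a version of Povzner's. Let $\Sigma=\jx^2+\langle\xi_*\rangle^2$. The variable $\langle\xi'\rangle^2$ is uniform on a subinterval of $[0,\Sigma]$ centered at $\Sigma/2$. By convexity, $\int\langle\xi'\rangle^kd\sigma\leq\frac2{k+2}\Sigma^{k/2}$. If the smaller of $\jx^2$ and $\langle\xi_*\rangle^2$ is at most $1/k$ times the larger, then $\Sigma^{k/2}\leq2(\jx^k+\langle\xi_*\rangle^k)$. Otherwise $|\xi-\xi_*|\Sigma^{k/2}\leq C_k\varpi_k$. This gives \eqref{Povzner}.

Finally, $\N_0=2\int|\xi'_1-\xi'_{*1}|FF_*\,d\Omega$ and $FF_*\leq2F'F'_*+2(\sqrt{FF_*}-\sqrt{F'F'_*})^2$. This proves the first part of \eqref{QD}. The second part is the Cauchy--Schwarz inequality.
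\end{proof}

\subsection{Local existence}

\begin{proof}[Proof of Lemma \ref{local}]
For $F,G\geq0$, let $Q^+_<(F,G)$ be the part of $Q^+(F,G)$ where $|\xi'|\leq|\xi'_*|$. Then $Q^+(F,G)\leq Q^+_<(F,G)+Q^+_<(G,F)$. We claim that, for $k\geq k_0$,
\begin{equation}\label{Qless}
\jx^kQ^+_<(F,G)\leq\|G\|_{\infty,k}\big(\tfrac18\nu_F+C_k\|F\|_{\infty,5}\big).
\end{equation}
On the domain of integration, $|\xi'_*|^2\geq s^2:=\max(|\xi|^2-|\xi'|^2,|\xi|^2/2)$. So the plane integral in \eqref{Carleman} is at most $\frac{2\pi}{k-2}\langle s\rangle^{2-k}\|G\|_{\infty,k}$. If $|\xi|\geq1$ and $|\xi'|^2\leq|\xi|^2/k$, then $\langle s\rangle^{2-k}\leq16\jx^{-k}|\xi-\xi'|^2$. Otherwise $\langle s\rangle^{2-k}\leq C_k\jx^{-k}\langle\xi'\rangle^2$. Integration against $F(\xi')/|\xi-\xi'|$ proves \eqref{Qless}.

For $F\geq0$ and arbitrary $G$, we deduce
\begin{align*}
\jx^kQ^+(F,F)&\leq\|F\|_{\infty,k}\big(\tfrac14\nu_F+C_k\|F\|_{\infty,5}\big),\\
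\jx^k|Q^+(F,G)|&\leq\|G\|_{\infty,k}\big(\tfrac14\nu_F+C_k\|F\|_{\infty,k+1}\big),\\
\jx^k|Q^+(G,G)|&\leq C_k\|G\|_{\infty,k+1}\|G\|_{\infty,5}.
\end{align*}
The last two bounds use \eqref{Qless} also with $k+1$ in place of $k$.

Set $F^0=0$, and solve $(\T+\nu_{F^j})F^{j+1}=Q^+(F^j,F^j)$ with $F^{j+1}(t_0)=F_0$. The first bound and comparison along characteristics give, by induction, the estimate of the lemma for every $F^j$. We use $k=k_0$ first, which fixes the time interval, and then all larger $k$.

The differences $G^j=F^j-F^{j-1}$ satisfy
\[
(\T+\nu_{F^j})G^{j+1}=2Q^+(F^j,G^j)-Q^+(G^j,G^j)-\nu_{G^j}F^j .
\]
The right side, multiplied by $\jx^k$, is bounded by $\|G^j\|_{\infty,k}(\frac12\nu_{F^j}+C)$. By comparison, $\|G^j(t)\|_{\infty,k}\leq C2^{-j}e^{2C(t-t_0)}$. So $F^j$ converges to a nonnegative solution. The same estimate holds for every $j$ for the difference of two solutions, which proves uniqueness.
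\end{proof}

\end{document}
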